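\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Moduli of Coble and Enriques surfaces]{Moduli of Coble surfaces and classical Enriques surfaces in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach twelve numbers to a Coble surface or a classical Enriques surface in characteristic $2$ whose canonical covering has only ordinary double points. We prove that these numbers determine the surface, and we find all their possible values. It follows that the moduli spaces are open subsets of weighted projective spaces, hence rational. We also determine the automorphism group of every such surface.
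\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $k$ be an algebraically closed field of characteristic $2$. A smooth projective rational surface $S$ over $k$ is a {\it Coble surface} if $|-K_S|$ is empty and $|-2K_S|$ consists of a sum $B=B_1+\cdots+B_n$ of disjoint smooth rational curves, the boundary components. A {\it classical Enriques surface} is an Enriques surface whose canonical class has order $2$; for it we put $B=0$ and $n=0$. Over the complex numbers the two kinds of surfaces lie in one period space, in which Coble surfaces fill a divisor. The moduli spaces of complex Enriques surfaces and of complex Coble surfaces with $n=1$ are rational, by Kond\=o \cite{Ko} and by Dolgachev and Kond\=o \cite{DK1}.

Less is known in characteristic $2$. Liedtke \cite{Li} proved that the moduli of classical Enriques surfaces is irreducible and unirational. For Enriques surfaces whose canonical covering is inseparable and birational to a $K3$ surface, Ekedahl, Hyland and Shepherd-Barron \cite{EHS} described the moduli by means of a $\PP^1$-bundle over a period space of supersingular $K3$ surfaces. Katsura and Kond\=o \cite{KK} studied the canonical coverings of Coble surfaces, and classified the Coble surfaces with finite automorphism group. In this paper we give an explicit complete invariant, common to both kinds of surfaces.

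Let $S$ be a Coble surface or a classical Enriques surface. Up to a constant, there is a unique rational section $\sigma$ of $\omega_S^{\otimes 2}$ with divisor $-B$. In local coordinates write
$$\sigma=\varphi\,(dx\wedge dy)^{\otimes 2},\qquad \eta=d\varphi/\varphi .$$
The form $\eta$ is independent of the coordinates. We call $S$ {\it non-degenerate} if the zero scheme $Z$ of $\eta$ is finite and reduced. This means that the canonical covering has only singularities of type $A_1$, and it holds for a general classical Enriques surface. In this case $Z$ has $12-n$ points, and for $p\in Z$ the number
\begin{equation}\label{defc}
c_p=\frac{\varphi(p)^3}{\varphi_{xy}(p)^2}\in k^*
\end{equation}
is also independent of the coordinates. We put
$$P_S(T)=T^n\prod_{p\in Z}(T+c_p)=T^{12}+e_1T^{11}+e_2T^{10}+\cdots+e_{12}.$$
If $\sigma$ is multiplied by a constant, all the $c_p$ are multiplied by that constant.

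\begin{theorem}\label{main1}
\begin{itemize}
\item[(1)] Every non-degenerate $S$ has $e_1=0$ and $e_2\ne0$. Hence there is a unique choice of $\sigma$ with $e_2=1$.
\item[(2)] With this choice, $S\mapsto P_S$ is a bijection from the set of isomorphism classes of non-degenerate Coble surfaces and classical Enriques surfaces onto the set of all polynomials
$$T^{12}+T^{10}+e_3T^9+\cdots+e_{12},\qquad (e_3,\dots,e_{12})\in k^{10}.$$
\item[(3)] For $0\le n\le 10$, the non-degenerate surfaces with $n$ boundary components have the coarse moduli space
$$M_n=\{e_2\,e_{12-n}\ne0\}\subset\PP(2,3,\dots,12-n).$$
\end{itemize}
\end{theorem}

Thus the Coble surfaces form the hyperplane $e_{12}=0$ of $k^{10}$, and those with at least $n$ boundary components form a linear subspace of codimension $n$.

\begin{corollary}\label{rational}
In characteristic $2$, the moduli space of classical Enriques surfaces is rational. So is the moduli space of the Coble surfaces obtained from plane sextics with ten double points.
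\end{corollary}

Here rational means that a dense open part of the moduli problem has a rational coarse moduli space.

Next we turn to automorphisms. Let $E_{10}$ be the even unimodular lattice of signature $(1,9)$, let ${\rm O}^+(E_{10})$ be the group of isometries preserving the positive cone, and let $\Gamma$ be the kernel of its action on $E_{10}/2E_{10}$. Consider the space of words of even weight in $\FF_2^{12}$ modulo $(1,\dots,1)$, with half the weight as quadratic form. Let $\varepsilon_i$ denote the unit vectors. Number the twelve roots of $P_S$, let $\mu$ be the partition of $12$ given by their multiplicities, and let $R_\mu$ be the set of words $\varepsilon_i+\varepsilon_j$ $(i\ne j)$ for which the $i$-th and $j$-th roots are equal. We shall see that the span of $R_\mu$ embeds isometrically in $E_{10}/2E_{10}$. By Witt's theorem the embedding is unique up to ${\rm O}^+(E_{10})$. Let $W_\mu$ be the group generated by the reflections in all $(-2)$-vectors of $E_{10}$ whose class lies in $R_\mu$.

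\begin{theorem}\label{main2}
For every non-degenerate Coble surface or classical Enriques surface $S$,
$$\Aut(S)\cong\Gamma/(\Gamma\cap W_\mu).$$
In particular $\Aut(S)$ depends only on $\mu$, and it is $\Gamma$ if $P_S$ has no multiple root. If $S$ is an Enriques surface, then $W_\mu$ is the group generated by the reflections in its $(-2)$-curves.
\end{theorem}

The equality $\Aut(S)=\Gamma$ for generic Enriques surfaces is due to Barth and Peters \cite{BP} and to Nikulin over the complex numbers. Martin \cite{Mar} proved it in every characteristic, but in characteristic $2$ only for Enriques surfaces with \'etale canonical covering.

The main step is a formula for the Picard group modulo $2$ of a non-degenerate Enriques surface $Y$ (Theorem \ref{Pic}):
$$\Pic(Y)/2\Pic(Y)\cong\Bigl\{a\in k^{Z}\ :\ \sum_p a_p=0,\quad a_p^2+a_p=\frac{c_p}{e_2}\sum_q a_qc_q\ \text{ for all } p\Bigr\}.$$
The coordinates $a_p$ of a line bundle are the residues of a connection along the foliation $\eta=0$, in the spirit of Baum and Bott \cite{BB}. For a suitable half-fiber they are the positions of the singular fibers of its elliptic fibration, and these positions determine $Y$. No Torelli theorem for $K3$ surfaces is needed. To pass to Coble surfaces we vary a vector field on the canonical covering. For Enriques surfaces, the freeness of the tangent sheaf of the covering and the resulting pencil of quotients are due to \cite{EHS}; see also Schr\"oer \cite{Sch} and Matsumoto \cite{Mat}. We show that moving in this pencil translates the variable $T$. Degenerate surfaces, which include those with non-zero conductrix in \cite{KK}, are not classified here.

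Section \ref{sec2} collects known results and three lemmas on elliptic fibrations. Section \ref{sec3} computes the Picard group modulo $2$. We prove Theorem \ref{main1} (1), (2) for Enriques surfaces in Section \ref{sec4} and for Coble surfaces in Section \ref{sec5}. Section \ref{sec6} treats moduli and automorphisms, and ends with examples.

\section{Preliminaries}\label{sec2}

We write $e_i(a)$ for the $i$-th elementary symmetric function of a tuple $a$.

\subsection{Vector fields}\label{vf}
Let $D$ be a $2$-closed rational vector field on a smooth surface $S$, and let $(D)$ be its divisor. A curve is {\it integral} if it is generically tangent to the foliation defined by $D$. Assume that $D$ has no isolated singular point. By Rudakov and Shafarevich \cite{RS}, the quotient $\pi:S\to S^D$ is a smooth surface and
$$K_S\sim\pi^*K_{S^D}+(D).$$
Moreover, an irreducible curve $C$ with image $C'$ has $C^2=2C'^2$ if it is integral, and $2C^2=C'^2$ otherwise. A regular vector field with $D^2=D$ is the same as an action of $\mu_2$, that is, a grading of the structure sheaf by the eigenvalues $0,1$ of $D$.

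\subsection{The numbers $c_p$}
A change of coordinates multiplies $\varphi$ by $j^2$, where $j$ is the Jacobian. So $\eta$ is well defined; it is the form considered in \cite[\S3]{KK}. It is a section of $\Omega^1_S(\log B)$ with residue $1$ along $B$, so $Z\cap B=\emptyset$. Since $B_i^2=-4$ and $K_S^2=-n$, a finite $Z$ has length $c_2(\Omega^1_S(\log B))=12-n$.

We have $\varphi_{xx}=\varphi_{yy}=0$. Hence a zero $p$ is isolated and reduced if and only if $\varphi_{xy}(p)\neq0$. The canonical covering $X\to S$ is given locally by $z^2=1/\varphi$, and the same condition says that $X$ has a point of type $A_1$, or {\it node}, over $p$. A change of coordinates multiplies $\varphi_{xy}(p)$ by $j(p)^3$. Therefore (\ref{defc}) is well defined.

\subsection{Enriques surfaces}\label{enr}
We use the following facts on a classical Enriques surface $Y$ (see \cite{CDL}). One has ${\rm H}^0(\omega_Y)={\rm H}^1(\omega_Y)=0$ and $\Pic(Y)/\la K_Y\ra=\Num(Y)\cong E_{10}$. The group $W_Y$ generated by the reflections in $(-2)$-curves has the nef cone as a fundamental domain. Up to sign and $W_Y$, every line bundle with primitive isotropic class is a half-fiber of a genus $1$ fibration. Such a fibration has exactly two half-fibers $F_0,F_1$. They satisfy $K_Y\sim F_1-F_0$, and $\OO_{F_i}(F_i)$ has order $2$. In particular, half-fibers and $(-2)$-curves generate $\Pic(Y)$. The Jacobian of an elliptic fibration on $Y$ is a rational surface.

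The quadratic form $v^2/2$ on $E_{10}/2E_{10}$ has $528$ zeros, and ${\rm O}^+(E_{10})$ surjects onto its orthogonal group. So every non-zero class is represented by a primitive isotropic vector or by a $(-2)$-vector. The orthogonal complement of a $(-2)$-vector is $U\oplus E_7$, where $U$ is the hyperbolic plane; it is generated by isotropic vectors. Finally, if $Y$ has no $(-2)$-curve, then every element of $\Gamma$ is induced by an automorphism. This goes back to Coble; see Allcock \cite{All} for a proof in every characteristic.

\subsection{Elliptic fibrations}
Let $J\to\PP^1$ be a relatively minimal rational elliptic surface with a section, and let $K=k(t)$ be the function field of the base. Ogg--Shafarevich theory \cite[Chapter 4]{CDL} says that
\begin{equation}\label{OS}
{\rm H}^1(K,J_K)\longrightarrow\bigoplus_{v\in\PP^1}{\rm H}^1(K_v,J_K)
\end{equation}
is bijective. The relatively minimal model of a torsor has $\chi(\OO)=1$. Its multiple fibers lie over the points with non-zero local class, and its other fibers are those of $J$.

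We call $J$ {\it normalized} if its generic fiber is ordinary and its fiber over $t=\infty$ is a supersingular elliptic curve.

\begin{lemma}\label{disc}
The singular fibers of a normalized $J$ are of type ${\rm I}_m$. Taking the zeros of the discriminant gives a bijection from the normalized $J$, up to isomorphism over $\PP^1$, to the unordered tuples $a\in k^{12}$ with $e_1(a)=e_2(a)=0$ and $e_3(a)\ne0$.
\end{lemma}

\begin{proof}
The Hasse invariant is the coefficient of $xy$ in a Weierstrass equation. It is a non-zero linear form vanishing at $\infty$. So $J$ is given by
$$y^2+xy+A_3y=x^3+A_2x^2+A_4x+A_6,\qquad A_i\in k[t],\quad\deg A_i\le i.$$
Every singular fiber is multiplicative, and the $j$-invariant is $1/\Delta$, where
$$\Delta=A_3^4+A_3^3+A_2A_3^2+A_3A_4+A_4^2+A_6 .$$
If $\beta$ is the coefficient of $t^3$ in $A_3$, then $\Delta=\beta^4t^{12}+\beta^3t^9+(\text{terms of degree}\le8)$. The fiber at $\infty$ is smooth if and only if $\beta\ne0$. Hence $e_1(a)=e_2(a)=0$ and $e_3(a)=1/\beta$.

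Thus $a$ determines $\Delta$, and so it determines $J$ up to a quadratic twist. A twist which keeps all fibers semistable is unramified over $\PP^1$, hence trivial. Conversely, given $a$, take $A_3=t^3/e_3(a)$ and $A_4=0$. The terms of degree $\le8$ in $\Delta$ can then be prescribed by choosing $A_2$ and $A_6$.
\end{proof}

\begin{lemma}\label{half}
Let $F_0,F_1$ be the half-fibers of a genus $1$ fibration on a classical Enriques surface, and let $w$ be a coordinate on the base with divisor $2F_0-2F_1$. Then $\eta=dw/w$. If $F_0$ is smooth, then $\eta$ restricts to a nowhere vanishing form on $F_0$, and the fibration has a section over $k((\sqrt w))$.
\end{lemma}

\begin{proof}
We have $\sigma=w\rho^2$ for a $2$-form $\rho$ with divisor $F_1-F_0$. This gives $\eta=dw/w$. Let $f_i$ be local equations of $F_0$ and write $w=u_if_i^2$, so that $\eta=du_i/u_i$. If $\eta$ restricted to zero on the smooth curve $F_0$, the $u_i$ would be squares on $F_0$, and their square roots would trivialize $\OO_{F_0}(F_0)$. So the restriction is non-zero, and it has no zero because $F_0$ has genus $1$. For $q\in F_0$, the curve $u_i=u_i(q)$ is then transversal to $F_0$ at $q$, and on it $w=u_i(q)f_i^2$. This is the required section.
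\end{proof}

\begin{lemma}\label{torsor}
Let $J$ be normalized, with smooth fibers over $0$ and $1$. Up to isomorphism, there is exactly one classical Enriques surface with an elliptic fibration which has Jacobian $J$ and smooth half-fibers over $0$ and $1$. It is non-degenerate.
\end{lemma}

\begin{proof}
Let $v$ be $0$ or $1$, and write $R=k[[w]]$ for the ring of integers of $K_v$. The fiber over $v$ is ordinary, so the kernel of Frobenius on $J_R$ is $\mu_2$. A torsor splits over $K_v^{1/2}$ if and only if its Frobenius twist is trivial, that is, if and only if it comes from ${\rm H}^1_{\rm fl}(K_v,\mu_2)=K_v^*/K_v^{*2}$. Units give the trivial torsor, because ${\rm H}^1(R,J_R)=0$. So at most one non-zero local class splits over $K_v^{1/2}$. Uniqueness now follows from Lemma \ref{half} and (\ref{OS}).

The class of $w$ has the regular model $(J_R\otimes_RR[\sqrt w])/\mu_2$, where $\mu_2$ acts diagonally and freely. Its special fiber is $2F$ with $F=J_v/\mu_2$. The bundle $\OO_F(F)$ corresponds to the non-trivial torsor $J_v\to F$, so it has order $2$ and the double fiber is tame. By (\ref{OS}) there is an elliptic surface $Y$ with these double fibers $2F_0,2F_1$ over the two points and no other multiple fiber. The canonical bundle formula gives $K_Y\sim F_1-F_0$, so $Y$ is a classical Enriques surface. By Lemma \ref{half}, the zero scheme of $\eta$ is the critical scheme of the fibration outside $F_0\cup F_1$. It consists of the nodes of the fibers, and it is reduced.
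\end{proof}

\section{The Picard group modulo $2$}\label{sec3}

In this section $Y$ is a non-degenerate classical Enriques surface. We fix $\sigma$ and regard $c=(c_p)$ as an element of $k^Z=k^{12}$. We write $\one=(1,\dots,1)$ and $\la a,b\ra=\sum a_pb_p$.

\subsection{Residues of a line bundle}
For a function $f$ put $\partial f=df\wedge\eta$. In local coordinates $\partial f=\delta(f)\,dx\wedge dy$, where
$$\delta=\frac{\varphi_y\partial_x+\varphi_x\partial_y}{\varphi},\qquad \delta^2=h\delta,\qquad h=\frac{\varphi_{xy}}{\varphi}.$$
In coordinates centered at $p\in Z$, the field $\delta$ vanishes at $p$ and has linear part $h(p)(x\partial_x+y\partial_y)$.

A {\it partial connection} on a line bundle $L$ is an additive map $\nabla:L\to L\otimes\omega_Y$ with $\nabla(fs)=f\nabla s+s\otimes\partial f$. If $g_{ij}$ are transition functions of $L$, the obstruction to its existence is the class of $\partial g_{ij}/g_{ij}$ in ${\rm H}^1(\omega_Y)=0$. Two of them differ by an element of ${\rm H}^0(\omega_Y)=0$. So every $L$ has exactly one partial connection. For a local generator $s$ write $\nabla s=s\otimes\alpha\,dx\wedge dy$, and put
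$$a_p(L)=\alpha(p)/h(p)\qquad(p\in Z).$$

\begin{lemma}\label{AS}
This defines a homomorphism $a:\Pic(Y)\to k^{12}$ with $a(K_Y)=\one$. There is a homomorphism $\lambda:\Pic(Y)\to k$ such that
\begin{equation}\label{curv}
\delta(\alpha)+\alpha^2+h\alpha=\lambda(L)\varphi .
\end{equation}
In particular, for all $p\in Z$,
\begin{equation}\label{ASeq}
a_p(L)^2+a_p(L)=\lambda(L)\,c_p .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be the left side of (\ref{curv}); it is the $2$-curvature of $\nabla$. Replacing $s$ by $gs$ adds $\delta(g)/g$ to $\alpha$. This changes neither $\alpha(p)$ nor $\psi$. Replacing $dx\wedge dy$ by $u^{-1}dx\wedge dy$ replaces $\delta,\alpha,h,\psi$ by
$$u\delta,\quad u\alpha,\quad uh+\delta(u),\quad u^2\psi.$$
So $a_p(L)$ is well defined, and $\psi\,(dx\wedge dy)^{\otimes2}$ is a global section of $\omega_Y^{\otimes2}$. It is therefore a constant multiple of $\sigma$. Both $\alpha$ and $\psi$ are additive in $L$. Evaluating (\ref{curv}) at $p$ and dividing by $h(p)^2$ gives (\ref{ASeq}). The same transformation rules show that $s=dx\wedge dy$, $\alpha=h$ defines a partial connection on $\omega_Y$. Hence $a(K_Y)=\one$.
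\end{proof}

Let $b:\tilde Y\to Y$ be the blowing-up of $Z$, with exceptional divisor $E=\sum E_p$. In the chart over $p$ with coordinates $x$ and $y/x$ we have
\begin{equation}\label{radial}
\delta(x)/x\equiv h(p),\qquad\delta(y/x)\equiv0\pmod x,
\end{equation}
and similarly in the other chart. The next proof is Bott's vanishing argument.

\begin{lemma}\label{Bott}
For all $L,M\in\Pic(Y)$ we have $\la a(L),a(M)\ra=L\cdot M$ in $k$.
\end{lemma}

\begin{proof}
Consider the class
$$\xi(L)=c_1(b^*L)+\sum_pa_p(L)\,c_1(E_p)\in{\rm H}^1(\tilde Y,\Omega^1_{\tilde Y}).$$
Choose an affine covering of $\tilde Y$, generators $s_i$ of $b^*L$ coming from $Y$, and equations $f_{p,i}$ of $E_p$. Then $\xi(L)$ is represented by
$$\xi_{ij}=d\log(s_i/s_j)+\sum_pa_p(L)\,d\log(f_{p,i}/f_{p,j}).$$
Put $\beta_i=\nabla s_i/s_i+\sum_pa_p(L)\,\partial f_{p,i}/f_{p,i}$, so that $\xi_{ij}\wedge\eta=\beta_i+\beta_j$. By (\ref{radial}), $\beta_i$ is a local section of $b^*\omega_Y$ which vanishes along $E$. The sheaf $b^*\omega_Y(-E)$ is the image of $b^*\Omega^1_Y$ under $\wedge\eta$. Hence $\beta_i=\gamma_i\wedge\eta$ for regular $1$-forms $\gamma_i$.

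Thus $\xi(L)$ is represented by the cocycle $\xi_{ij}+\gamma_i+\gamma_j$, whose terms are rational multiples of $\eta$. The same holds for $M$, so the cup product $\xi(L)\,\xi(M)$ is zero. On the other hand, this product equals $L\cdot M-\sum a_p(L)a_p(M)$ in ${\rm H}^2(\omega_{\tilde Y})=k$.
\end{proof}

\begin{lemma}\label{leaf}
Let $C\subset Y$ be an irreducible curve which is integral for $\delta$, for example a rational curve. Then $\lambda(C)=0$ and $e_2(a(C))=C^2/2$ in $k$. A $(-2)$-curve $C$ contains exactly two points $p,q$ of $Z$, and $a(C)=\varepsilon_p+\varepsilon_q$. The reflection in $C$ interchanges $a_p(L)$ and $a_q(L)$ and leaves the other coordinates of $a(L)$ unchanged.
\end{lemma}

\begin{proof}
A rational curve is integral because $\eta$ pulls back to zero on $\PP^1$. If $f$ is a local equation of $C$, then $f$ divides $\delta(f)$. So $\nabla(1)=0$ defines the partial connection on $\OO_Y(C)$, and $\alpha=\delta(f)/f$. Hence $\lambda(C)=0$. By Euler's formula, $a_p(C)$ is the multiplicity $m_p$ of $C$ at $p$, taken modulo $2$.

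By (\ref{radial}), the foliation on $\tilde Y$ has no isolated singular point, and its divisor class is $E-b^*K_Y$. By \S\ref{vf}, the quotient of $\tilde Y$ is smooth with numerically trivial canonical class, so its intersection form is even. The proper transform of $C$ is integral. Therefore its square $C^2-\sum m_p^2$ is divisible by $4$. So the number $N$ of odd $m_p$ is congruent to $C^2$ modulo $4$, and $e_2(a(C))=\binom N2=C^2/2$ in $k$.

If $C$ is a $(-2)$-curve, then $\eta$ gives a section of its conormal bundle $\OO_{\PP^1}(2)$ with zero scheme $Z\cap C$. So $Z\cap C$ consists of two points $p,q$. By Lemma \ref{Bott}, $L\cdot C=a_p(L)+a_q(L)$ in $k$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{position}
Let $F_0,F_1$ be the half-fibers of a genus $1$ fibration on $Y$. Then $\lambda(F_0)\ne0$ if and only if $F_0$ and $F_1$ are smooth. In this case the fibration is elliptic, and there is a unique coordinate $t$ on the base for which $F_0,F_1$ lie over $1,0$ and the Jacobian is normalized. The zeros of its discriminant are the twelve numbers $a_p(F_0)$.
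\end{lemma}

\begin{proof}
Put $\lambda=\lambda(F_0)$. Since $\lambda(K_Y)=0$, this is also $\lambda(F_1)$. A half-fiber which is not smooth is a sum of rational curves, and then $\lambda=0$ by Lemma \ref{leaf}.

Assume that both are smooth. By Lemma \ref{half}, they are not integral and do not meet $Z$, and $Z$ is the critical scheme of the fibration outside $F_0\cup F_1$. So the fibration is elliptic, its other singular fibers are of type ${\rm I}_m$, and $Z$ is the set of their nodes. These nodes account for all twelve zeros of the discriminant of the Jacobian.

Let $\rho=\nabla(1)\in{\rm H}^0(\omega_Y(F_0))$, where $1$ is the canonical section of $\OO_Y(F_0)$. Since $F_0$ is not integral, $\rho\ne0$. So $\rho$ is a rational $2$-form with divisor $F_1-F_0$, and $w=\sigma/\rho^2$ is a coordinate on the base. Outside $F_0\cup F_1$ we may use the generator $s=1$. There $\rho=\alpha\,dx\wedge dy$ with $\alpha$ a unit, and $\varphi=w\alpha^2$. Hence $a_p=a_p(F_0)$ is non-zero and $c_p=w(p)a_p^2$. By symmetry $a_p+1=a_p(F_1)$ is also non-zero. Now (\ref{ASeq}) gives $\lambda\ne0$ and
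$$a_p=t(p),\qquad\text{where } t=\frac1{1+\lambda w}.$$
In particular the fiber over $t=\infty$ is smooth.

The vector field $v=\delta/\alpha$ is tangent to the fibers and has no zero on any smooth non-multiple fiber. By (\ref{curv}),
$$v^2=\frac{h\alpha+\delta(\alpha)}{\alpha^2}\,v=(1+\lambda w)\,v .$$
An elliptic curve is supersingular if and only if a non-zero vector field on it has square zero. So the fiber over $t=\infty$ is supersingular and the general fiber is ordinary. The coordinate is unique because the Hasse invariant has only one zero.
\end{proof}

\subsection{The image of the residue map}\label{image}
Let $V\subset k^{12}$ be the hyperplane $e_1=0$. On $V$, the quadratic form $e_2$ has polar form $\la\ ,\ \ra$. Its radical is $k\one$, and $e_2(\one)=0$. For any $c\in V$ with $e_2(c)\neq0$ define
$$s_c(a)=a+\frac{\la a,c\ra}{e_2(c)}\,c,\qquad\Lambda_c=\{a\in V\ :\ a^{(2)}=s_c(a)\},$$
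where $a^{(2)}=(a_p^2)$. The map $s_c$ is an involution preserving $e_2$. So $\Lambda_c$ is the fixed set of the bijective $2$-linear map $a\mapsto s_c(a^{(2)})$. Hence $\Lambda_c\otimes_{\FF_2}k=V$, and $\Lambda_c$ has $2^{11}$ elements. For $a\in\Lambda_c$ we have $e_2(a)^2=e_2(a^{(2)})=e_2(a)$. Thus $\Lambda_c/\FF_2\one$ is a non-degenerate quadratic space of dimension $10$ over $\FF_2$.

\begin{theorem}\label{Pic}
The invariants of $Y$ satisfy $e_1(c)=0$ and $e_2(c)\ne0$. The map $a$ induces an isomorphism $\Pic(Y)/2\Pic(Y)\cong\Lambda_c$, and
$$e_2(a(L))=L^2/2,\qquad\lambda(L)=\la a(L),c\ra/e_2(c).$$
\end{theorem}

\begin{proof}
Lemma \ref{Bott} with $M=K_Y$ shows that $a(L)\in V$. Since $\Num(Y)$ is unimodular and $a(K_Y)=\one$, the same lemma shows that $a$ sends a basis of $\Pic(Y)/2\Pic(Y)$ to a basis of $V$. It also shows that $e_2(a(L))-L^2/2$ is additive in $L$. This function vanishes on $K_Y$, and on rational curves by Lemma \ref{leaf}. By Lemmas \ref{position} and \ref{disc}, it vanishes on the half-fibers of a fibration when both are smooth. These classes generate $\Pic(Y)$, so it is zero.

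Suppose that $\lambda(L)c\in k\one$ for all $L$. By (\ref{ASeq}), every $a(L)$ then lies in $\FF_2^{12}+k\one$. So $E_{10}/2E_{10}$ is isometric to the space of even words in $\FF_2^{12}$ modulo $\one$. The quadratic form on this space has $1+\binom{12}{4}=496$ zeros rather than $528$, a contradiction. Hence $\lambda\ne0$ and $c\notin k\one$.

The $L$ with $\lambda(L)\ne0$ generate $\Pic(Y)$. Take such an $L$ and write $a=a(L)$. Summing (\ref{ASeq}) over $p$ gives $e_1(c)=0$. Since $e_2(a)\in\FF_2$, we have $e_2(a+\lambda(L)c)=e_2(a^{(2)})=e_2(a)$. That is,
$$\la a,c\ra=\lambda(L)\,e_2(c).$$
By additivity this holds for all $L$. The $a(L)$ span $V$ and $c$ is not in the radical, so $e_2(c)\ne0$. Now (\ref{ASeq}) says that $a(L)\in\Lambda_c$. Both groups have $2^{11}$ elements, so $a$ induces an isomorphism.
\end{proof}

\section{Classification of Enriques surfaces}\label{sec4}

\begin{proposition}\label{Enriques}
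Let $c\in(k^*)^{12}$ satisfy $e_1(c)=0$ and $e_2(c)\ne0$. Up to isomorphism, there is exactly one non-degenerate classical Enriques surface whose invariants are $c$, up to order and a common factor.
\end{proposition}

\begin{proof}
The isotropic vectors of $\Lambda_c$ span $V$, and $c$ is not in the radical. So there is $a\in\Lambda_c$ with $e_2(a)=0$ and $\lambda=\la a,c\ra/e_2(c)\ne0$. Since $a_p^2+a_p=\lambda c_p$, no $a_p$ is $0$ or $1$. By Newton's formula,
$$e_3(a)=\sum a_p^3=\la a,a+\lambda c\ra=\lambda^2e_2(c)\ne0.$$
Lemma \ref{disc} gives a normalized $J$ whose discriminant has the zeros $a_p$. Lemma \ref{torsor} gives a non-degenerate classical Enriques surface $Y$ with Jacobian $J$ and smooth half-fibers over $0$ and $1$. By Lemma \ref{position} and (\ref{ASeq}), its invariants are proportional to $a_p^2+a_p=\lambda c_p$. This proves existence.

Let $Y'$ be any non-degenerate classical Enriques surface with invariants $c$. By Theorem \ref{Pic}, there is $L\in\Pic(Y')$ with $a(L)=a$. Its class in $\Num(Y')/2\Num(Y')$ is non-zero and isotropic, so we may take $L$ primitive and isotropic. Up to sign, an element of $W_{Y'}$ sends $L$ to a half-fiber $F_0$. By Lemma \ref{leaf}, $\lambda(F_0)\ne0$ and $a(F_0)$ is a permutation of $a$. By Lemmas \ref{position} and \ref{disc}, the fibration $|2F_0|$ has Jacobian $J$ and smooth half-fibers over $0$ and $1$. Hence $Y'\cong Y$ by Lemma \ref{torsor}.
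\end{proof}

\section{The canonical covering and Coble surfaces}\label{sec5}

Let $\bar X$ be a projective surface with exactly twelve singular points, all of them nodes. Assume that ${\rm H}^1(\OO_{\bar X})=0$ and that $\omega_{\bar X}$ is generated by a global section $\theta$. We call a vector field $D$ on $\bar X$ {\it admissible} if $D^2=D$, if $D$ has no zero on the smooth locus, and if its Lie derivative satisfies $L_D\theta=\theta$. We say that a vector field {\it fixes} a node if it preserves the maximal ideal.

A non-degenerate $S$ gives such a pair. Its canonical covering $X$ has trivial dualizing sheaf and ${\rm H}^1(\OO_X)=0$ (\cite{BM}, \cite[Theorem 3.1]{KK}). It has $12-n$ nodes. It is smooth over $B$, and the curves over the $B_i$ are $(-2)$-curves. Contracting them gives $\bar X$. Outside $B$ write $X$ as $\zeta^2=\varphi$. Then
\begin{equation}\label{theta}
D=\zeta\partial_\zeta,\qquad\theta=\varphi\,d\zeta\wedge dx/\varphi_y
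\end{equation}
do not depend on the coordinates, and $D$ is admissible.

\begin{lemma}\label{pencil}
Let $D$ be admissible.
\begin{itemize}
\item[(1)] If $D$ fixes a node, it acts as the identity on $\mathfrak m/\mathfrak m^2$ there.
\item[(2)] The tangent sheaf of $\bar X$ is free, with a basis $D,D'$ such that $[D,D']=D'$. The field $D'$ is unique up to a constant, and $D_u=D+uD'$ is admissible for every $u\in k$.
\item[(3)] For every node $p$ there is a unique $u_p\in k$ such that $D_{u_p}$ fixes $p$.
\end{itemize}
\end{lemma}

\begin{proof}
At a node $x_3^2=x_1x_2$, the tangent sheaf is free with basis $\partial_3$ and $\nu=x_1\partial_1+x_2\partial_2$. A field $f\partial_3+g\nu$ fixes the node if and only if $f(0)=0$.

(1) Write $D=f\partial_3+g\nu$. Its divergence with respect to $dx_3\wedge dx_1/x_1$ is $\partial_3f+\nu g$. So $L_D\theta=\theta$ gives $(\partial_3f)(0)=1$. Thus $D$ acts on $\mathfrak m/\mathfrak m^2$ as an idempotent with eigenvalues $g(0),g(0),1$. Choose three generators of $\mathfrak m$ which are eigenvectors. If $g(0)=0$, then $D$ vanishes along the curve defined by the one generator of eigenvalue $1$, which is excluded. So $g(0)=1$.

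(2) By the above, $D$ is part of a local basis of the tangent sheaf $T$ at every point. We get an exact sequence $0\to\OO D\to T\to\OO\to0$. It splits because ${\rm H}^1(\OO)=0$. Let $D,D''$ be a basis. Applying $D$ to the constant $\theta(D,D'')$ gives $\theta(D,[D,D''])=\theta(D,D'')$. So $D$ and $D'=[D,D'']$ form a basis, and $[D,D']=D'$ because $D^2=D$.

The Lie algebra ${\rm H}^0(T)$ has derived algebra $kD'$ and trivial center. The field $D'^2$ commutes with $D$ and $D'$, so it is zero. Hence $D_u^2=D+u[D,D']=D_u$. The field $D_u$ has no zero on the smooth locus. Applying it to the constant $\theta(D_u,D')$ gives $L_{D_u}\theta=\theta$.

(3) It suffices to show that $D'=f\partial_3+g\nu$ does not fix the node. If $f(0)=0$, then $g(0)\ne0$ since $D'$ is part of a basis. Then $D'^2x_1\ne0$, a contradiction.
\end{proof}

\begin{proposition}\label{translate}
Let $X_u$ be the blowing-up of $\bar X$ at the nodes fixed by $D_u$, and let $S_u=X_u^{D_u}$. Then $S_u$ is a non-degenerate Coble surface or classical Enriques surface, and the pair attached to it is $(\bar X,D_u)$. For a suitable choice of $\sigma$,
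$$P_{S_u}(T)=\prod_p\bigl(T+(u+u_p)^2\bigr),$$
where $p$ runs over the twelve nodes.
\end{proposition}

\begin{proof}
Replacing $D$ by $D_u$, we may assume $u=0$. Write $X=X_0$ and $S=S_0$. By Lemma \ref{pencil} (1), $D$ is the Euler field at a fixed node. So on $X$ it vanishes simply along the exceptional curve, which is not integral, and it has no isolated singular point there. Hence $S$ is smooth along the image of this curve, and the image is a smooth rational curve of square $-4$. Let $B$ be the sum of these images.

At a node which is not fixed, there is a unit of eigenvalue $1$. So locally $\OO_X=\OO_S[z]/(z^2-f)$ with $f\in\mathfrak m_S$. If $f\notin\mathfrak m_S^2$, then $S$ is a singular hypersurface $G(x,y,f)=0$, and $X$ is given by $G(x,y,z^2)=0$. The quadratic part of this equation does not involve $z$, which is impossible for a node. So $f\in\mathfrak m_S^2$, and $S$ has embedding dimension $2$. At the remaining points $S$ is smooth by \S\ref{vf}.

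The grading gives $\OO_X=\OO_S\oplus L^{-1}$ with $L^2\cong\OO_S(B)$. Locally $X$ is $z^2=f$, and $\theta=g\,dz\wedge dx/f_y=g\,dz\wedge dy/f_x$ with $g$ a unit. The condition $L_D\theta=\theta$ says that $g\in\OO_S$. So $\theta$ trivializes $\omega_S\otimes L$, and $B\sim-2K_S$. Also ${\rm H}^1(\OO_S)=0$ and ${\rm H}^0(\omega_S)={\rm H}^0(L^{-1})=0$. If $B=0$, then $S$ is a classical Enriques surface. Otherwise $S$ is rational by Castelnuovo's criterion. In that case $|-2K_S|=\{B\}$, and $|-K_S|$ is empty because $B$ is reduced; so $S$ is a Coble surface. In both cases $X$ is the canonical covering, and it has only nodes.

It remains to compute $c_p$ at a node $p$ which is not fixed. We use (\ref{theta}), with $x,y$ centered at $p$. Write
$$D'=f\partial_\zeta+g(\varphi_y\partial_x+\varphi_x\partial_y).$$
Then $\kappa=\theta(D,D')=\zeta\varphi g$ is a non-zero constant, independent of $p$. Lemma \ref{pencil} (1), applied to $D_{u_p}$, gives
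$$x\equiv D_{u_p}(x)=u_pg\varphi_y\equiv u_p\,g(p)\,\varphi_{xy}(p)\,x\pmod{\mathfrak m^2}.$$
Therefore $\kappa u_p=\zeta(p)\varphi(p)/\varphi_{xy}(p)$, and $c_p=\kappa^2u_p^2$. The fixed nodes have $u_p=0$ and give the factor $T^n$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main1} (1), (2)}]
Let $S$ be non-degenerate, with pair $(\bar X,D)$, so that $S=S_0$. Scale $D'$ so that the roots of $P_S$ are the $u_p^2$. Then
\begin{equation}\label{shift}
P_{S_u}(T)=P_S(T+u^2).
\end{equation}
For general $u$ this has no root $0$, so $S_u$ is an Enriques surface. A translation of $T$ does not change $e_1$, nor $e_2$ when $e_1=0$. So (1) follows from Theorem \ref{Pic}. Every polynomial in (2) has a translate with non-zero roots. So surjectivity follows from Proposition \ref{Enriques} and (\ref{shift}).

For injectivity, let $S$ and $S^*$ have the same polynomial, with data $(\bar X,D,D')$ and $(\bar X^*,D^*,D'^*)$ scaled as above. For general $u$, Proposition \ref{Enriques} gives $S_u\cong S_u^*$. This lifts to an isomorphism $\bar X\to\bar X^*$ which sends $D_u$ to $D_u^*$ and $D'$ to $\kappa D'^*$ for some $\kappa\in k^*$. Multiplication by $\kappa$ then preserves the unordered tuple $(u+u_p)$. Since $e_2\neq0$, we get $\kappa=1$. So $D$ is sent to $D^*$, and $S\cong S^*$.
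\end{proof}

\begin{corollary}\label{sameAut}
We have $\Aut(S_u)\cong\Aut(S)$ for all $u\in k$.
\end{corollary}

\begin{proof}
The automorphisms of $S_u$ correspond to the automorphisms of $\bar X$ preserving $D_u$. By the argument just given, these also preserve $D'$. So they form the group acting trivially on ${\rm H}^0(T_{\bar X})$, which does not depend on $u$.
\end{proof}

\section{Moduli and automorphisms}\label{sec6}

\subsection{The moduli spaces}
By a family we mean a smooth projective morphism over a $k$-scheme of finite type, together with a relatively smooth divisor, whose geometric fibers are non-degenerate pairs $(S,B)$ with $n$ boundary components. Put $m=12-n$. Since ${\rm H}^1(\OO_S)=0$, the section $\sigma$ extends locally over the base. The scheme $Z$ is finite \'etale of degree $m$ over the base, and (\ref{defc}) defines a unit on $Z$. Let $H\subset\PP^{m-1}$ be the hyperplane $\sum c_p=0$.

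\begin{proposition}\label{etale}
A non-degenerate pair $(S,B)$ has a universal formal deformation. The map $(c_p)_{p\in Z}$ identifies its base with the completion of $H$ at the corresponding point.
\end{proposition}

\begin{proof}
Put $T=T_S(-\log B)$. Its determinant is $\OO(-K_S-B)\cong\omega_S$. So contraction with $\eta$ gives
$$0\to\omega_S\to T\to I_Z\to0 .$$
Hence ${\rm H}^0(T)=0$. Since $T^\vee\otimes\omega_S\cong T$, also ${\rm H}^2(T)=0$. So a universal deformation exists and has a smooth base. It is algebraizable because ${\rm H}^2(\OO_S)=0$. By Theorem \ref{main1} (1) for its geometric generic fiber, the base maps into $H$. The exact sequence
$$0\to{\rm H}^1(T)\to{\rm H}^1(I_Z)=k^Z/k\to{\rm H}^2(\omega_S)\to0$$
shows that the base has dimension $m-2=\dim H$.

Let $v_{ij}$ be a cocycle in $T$ defining a first order deformation. Write $\eta(v_{ij})=g_i-g_j$ with regular functions $g_i$. The image of the cocycle in $k^Z/k$ is $(g_i(p))_p$. We have $L_v\sigma=\eta(v)\sigma$ for every vector field $v$. So $\sigma$ extends as $(1+\epsilon g_i)\sigma$ on the $i$-th chart. In (\ref{defc}) the denominator is a square, so it is constant to first order. The motion of the point $p$ does not affect the numerator, because $d\varphi$ vanishes at $p$. Hence $c_p$ becomes $(1+\epsilon g_i(p))c_p$. The differential of our map is therefore injective, and the proposition follows.
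\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main1} (3)}]
Let $H^\circ\subset H$ be the open set $e_2e_m\neq0$. For $m\ge3$, the affine cone over $H$ is finite of degree $m!$ over ${\rm Spec}\,k[e_2,\dots,e_m]$, and $\mathfrak S_m$ acts faithfully on it. By normality its ring of invariants is $k[e_2,\dots,e_m]$. So $H^\circ/\mathfrak S_m=M_n$. For $m=2$ both sides are a point.

By Proposition \ref{etale}, $e_1=0$ in every family. So each family defines a morphism from its base to $M_n$. This is functorial, and it is bijective on geometric points by (2). By Proposition \ref{etale} and Artin's algebraization theorem, there is an \'etale covering $U\to H^\circ$ which carries a family with the given ordered invariants. This family is formally universal at each closed point.

Let $\Phi$ be a natural transformation from the moduli functor to a scheme $N$. It gives a morphism $U\to N$. By (2), its two pull-backs to the reduced scheme $U\times_{H^\circ}U$ agree on geometric points, so they are equal. Hence it descends to $H^\circ$. For the same reason it is invariant under $\mathfrak S_m$, so it factors uniquely through $M_n$. For an arbitrary family, $\Phi$ and the composite through $M_n$ agree on the completed local rings of the base, by formal universality. So they agree.
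\end{proof}

\subsection{Automorphisms}
Let $Y$ be a non-degenerate classical Enriques surface. We identify $\Num(Y)/2\Num(Y)$ with $\Lambda_c/\FF_2\one$ by Theorem \ref{Pic}. The vector $\varepsilon_p+\varepsilon_q$ lies in $\Lambda_c$ if and only if $c_p=c_q$. This gives the embedding of the span of $R_\mu$ used in the Introduction.

In the universal deformation of $Y$, line bundles and their partial connections extend uniquely. So we may identify $\Num(Y)$ with the numerical lattice of any geometric fiber, and the map $a$ commutes with specialization.

\begin{lemma}\label{Weyl}
We have $W_Y=W_\mu$. In particular, $Y$ contains a $(-2)$-curve if and only if $P_Y$ has a multiple root.
\end{lemma}

\begin{proof}
Lemma \ref{leaf} gives $W_Y\subset W_\mu$. The set of $(-2)$-vectors $r$ with class in $R_\mu$ is stable under $W_Y$. So it suffices to show that no such $r$ is orthogonal to an ample class; for then $r^\perp$ meets the interior of no chamber of $W_Y$, and is a mirror of $W_Y$.

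Let $r$ have class $\varepsilon_p+\varepsilon_q$. Ample classes stay ample under generization. So, by Proposition \ref{etale}, we may assume that $c_p=c_q$ is the only coincidence among the invariants. Then $c$ is not in the span of $\one$ and $\varepsilon_p+\varepsilon_q$. By Theorem \ref{Pic}, $\lambda$ does not vanish on $r^\perp$. Hence there is a primitive isotropic $F\in r^\perp$ with $\lambda(F)\ne0$. After a change of sign and the action of $W_Y$ on the pair $(r,F)$, we may assume that $F$ is a half-fiber.

Since $F\cdot r=0$, we have $a_p(F)=a_q(F)$. By Lemma \ref{position}, $p$ and $q$ lie on one fiber. By (\ref{ASeq}) no other point of $Z$ lies on it, so it is a fiber $C+C'$ of type ${\rm I}_2$. By Lemma \ref{leaf}, $r\equiv C$ modulo $2$. Two roots of $F^\perp/F\cong E_8$ which are congruent modulo $2$ are equal up to sign. So $r=\pm C+2lF=\pm C+l(C+C')$ for an integer $l$. The reflection in $r$ thus lies in the group generated by the reflections in $C$ and $C'$. Therefore the original $r$ is a root of $W_Y$, and is orthogonal to no ample class.
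\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main2}}]
By (\ref{shift}) and Corollary \ref{sameAut}, we may assume that $S=Y$ is an Enriques surface. Let $\mathfrak S_c$ be the group of permutations of $Z$ preserving $c$. It acts faithfully on $\Lambda_c/\FF_2\one$, and it is generated by transpositions, which act as the reflections in $R_\mu$. So its preimage in ${\rm O}^+(\Num(Y))$ is $G=\Gamma W_\mu$. Let $G_0\subset G$ be the stabilizer of the nef cone. By Lemma \ref{Weyl},
$$G_0\cong G/W_\mu\cong\Gamma/(\Gamma\cap W_\mu).$$
An automorphism of $Y$ preserves $\sigma$ by Theorem \ref{main1} (1), so it acts through $G_0$. We show that $\Aut(Y)\to G_0$ is bijective.

Let $g$ be in the kernel. It fixes every point of $Z$. Since $a(K_Y)\ne0$, it then acts trivially on $\Pic(Y)$. Take a fibration with $\lambda(F_0)\neq0$, and let $J$ be its Jacobian. Then $g$ fixes the points $t=0,1,\infty$ of the base. So it acts on the generic fiber $Y_K$, and it acts trivially on $\Pic(Y_K)$. Here $\Pic^0(Y_K)=J(K)$ by Tsen's theorem. The group $J(K)$ is non-zero, because $J$ has no fiber of type ${\rm II}^*$. It has no point of order $2$: such a point exists only if the $j$-invariant is a square, whereas $\Delta$ has a non-zero term in $t^9$. Hence $g$ does not induce $-1$ on $J_K$, and $g$ is the translation by a point $x$. It fixes a divisor class of degree $2$, so $2x=0$. Thus $g=1$.

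Now let $\gamma\in G_0$ induce $\tau\in\mathfrak S_c$. By Proposition \ref{etale}, there is a deformation $\mathcal Y$ of $Y$ over $k[[s]]$ whose invariants $c(s)$ are pairwise distinct. There is also a deformation $\mathcal Y'$ with invariants $\tau c(s)$. By Proposition \ref{Enriques}, their geometric generic fibers are isomorphic. An isomorphism preserves the invariants, so it induces $\tau$ on $Z$. Hence it induces $\gamma$ modulo $2$. These fibers have no $(-2)$-curve. So by \S\ref{enr} we can change the isomorphism by an element of $\Gamma$ to make it induce $\gamma$.

The isomorphism is defined over a finite extension of $k((s))$, and it sends a relatively ample class to a relatively ample class. The theorem of Matsusaka and Mumford \cite[Theorem 2]{MM} says that an isomorphism between the generic fibers of two smooth polarized families over a discrete valuation ring extends, provided that a special fiber is not ruled. We obtain an automorphism of $Y$ inducing $\gamma$.
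\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{rational}}]
Non-degeneracy is an open condition, and $M_0$ and $M_1$ are rational. The moduli of classical Enriques surfaces is irreducible \cite{Li}, so the first assertion follows. Parametrized rational sextics with ten distinct double points also form an irreducible family. So it remains to find one whose Coble surface is non-degenerate.

Take $S$ with $n=1$ such that $P_S$ has no multiple root. A $(-2)$-curve on $S$ is disjoint from $B$. It would give a curve of negative square on $\bar X$, hence on the Enriques surface $S_u$ for general $u$. This contradicts Lemma \ref{Weyl}. By \cite[Proposition 9.1.2]{DK2}, $S$ has a birational morphism to $\PP^2$ which maps $B$ to a sextic. As $S$ has no $(-2)$-curve, the ten points blown up are distinct, and they are double points of the sextic.
\end{proof}

\begin{example}
If $P_Y$ has twelve distinct non-zero roots, then $Y$ has no $(-2)$-curve and $\Aut(Y)=\Gamma$. By the count of $\Gamma$-orbits in \cite{BP}, $Y$ has exactly $527$ elliptic fibrations up to automorphisms. They correspond to the non-zero isotropic vectors of $\Lambda_c/\FF_2\one$. Whenever $\la a,c\ra\ne0$, Lemma \ref{disc} gives a Weierstrass equation for the Jacobian of the fibration corresponding to $a$.
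\end{example}

\begin{example}
Every Coble surface with $n\ge9$ is non-degenerate. Indeed, $Z$ is finite for $n\ge5$ by \cite[Theorem 1.1]{KK}. At a non-reduced zero both $\varphi_x$ and $\varphi_y$ lie in $\mathfrak m^2$, so its length is at least $4>12-n$. Hence the Coble surfaces with nine boundary components correspond to the polynomials $T^9(T^3+T+e)$ with $e\in k^*$. There is exactly one with ten boundary components, and its polynomial is $T^{10}(T+1)^2$.

The last surface must be the surface of type VII in \cite{KK}, whose automorphism group is $\mathfrak S_5$. By Theorem \ref{main2}, all the translates $(T+v)^{10}(T+v+1)^2$ have this automorphism group. For $v=1$ we get the surface of type VII with two boundary components in \cite{KK}, and for $v\ne0,1$ we get a one-parameter family of classical Enriques surfaces.
\end{example}

\begin{thebibliography}{99}
\bibitem{All} D. Allcock, Congruence subgroups and Enriques surface automorphism groups, J. London Math. Soc. 98 (2018).
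\bibitem{BP} W. Barth and C. Peters, Automorphisms of Enriques surfaces, Invent. Math. 73 (1983).
\bibitem{BB} P. Baum and R. Bott, Singularities of holomorphic foliations, J. Differential Geom. 7 (1972).
\bibitem{BM} E. Bombieri and D. Mumford, Enriques' classification of surfaces in char. $p$, III, Invent. Math. 35 (1976).
\bibitem{CDL} F. Cossec, I. Dolgachev and C. Liedtke, Enriques surfaces I, Springer.
\bibitem{DK1} I. Dolgachev and S. Kond\=o, The rationality of the moduli spaces of Coble surfaces and of nodal Enriques surfaces, Izv. Math. 77 (2013).
\bibitem{DK2} I. Dolgachev and S. Kond\=o, Enriques surfaces II, Springer (numbering as quoted in \cite{KK}).
\bibitem{EHS} T. Ekedahl, J. M. E. Hyland and N. I. Shepherd-Barron, Moduli and periods of simply connected Enriques surfaces, arXiv:1210.0342.
\bibitem{KK} T. Katsura and S. Kond\=o, Coble surfaces in characteristic two, arXiv:2107.14537.
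\bibitem{Ko} S. Kond\=o, The rationality of the moduli space of Enriques surfaces, Compositio Math. 91 (1994).
\bibitem{Li} C. Liedtke, Arithmetic moduli and lifting of Enriques surfaces, J. Reine Angew. Math. 706 (2015).
\bibitem{Mar} G. Martin, Automorphisms of unnodal Enriques surfaces, arXiv:1908.00049.
\bibitem{Mat} Y. Matsumoto, Canonical coverings of Enriques surfaces in characteristic $2$, J. Math. Soc. Japan 74 (2022).
\bibitem{MM} T. Matsusaka and D. Mumford, Two fundamental theorems on deformations of polarized varieties, Amer. J. Math. 86 (1964).
\bibitem{RS} A. N. Rudakov and I. R. Shafarevich, Inseparable morphisms of algebraic surfaces, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).
\bibitem{Sch} S. Schr\"oer, Enriques surfaces with normal K3-like coverings, J. Math. Soc. Japan 73 (2021).
\end{thebibliography}

\end{document}
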